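\documentclass[12pt, a4paper]{article}

\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{rmk}[dfn]{Remark}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{emp}[dfn]{Example}
\newenvironment{prf}{\noindent \textit{Proof} \ }{\hfill $\Box$\medskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathfrak{A}}
\newcommand{\OP}{\mathfrak{D}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\tK}{\tilde{K}}
\newcommand{\p}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Bihamiltonian Hierarchies Beyond Formal Series:\\ Convergence and Exact Solutions}
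\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The deformations of a semisimple bihamiltonian structure of hydrodynamic type are known to exist as formal series in the dispersion parameter. We give these series an analytic meaning, for any number of components and arbitrary holomorphic central invariants. Every deformation has a representative with convergent symbols, which is obtained from an explicit Riemann--Hilbert problem. The resulting factorial bound is optimal: for the dispersionless KdV structure its order can be lowered only in the KdV and Camassa--Holm cases, and for the quantum cohomology of the projective plane it cannot be lowered. When the central invariants do not vanish, the formal hierarchy is the asymptotic expansion of a compatible system of holomorphic differential equations in a Banach space. This system realizes all formal solutions with analytic Cauchy data, and in the real case it has finite-gap solutions of every genus.
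\end{abstract}

\tableofcontents

\section{Introduction}

Dubrovin and Zhang \cite{DZ} proposed to classify integrable hierarchies by deforming bihamiltonian structures of hydrodynamic type. At the level of formal power series the semisimple case is now understood. The deformations are distinguished by their central invariants \cite{LZ1, DLZ1}, and all central invariants occur. The last fact was proved by Liu and Zhang \cite{LZ} for the dispersionless KdV hierarchy and by Carlet, Posthuma and Shadrin \cite{CPS} in general. Both proofs show that an obstruction group vanishes. They give neither a formula for the series nor a bound on its terms, so they do not tell whether the new hierarchies describe actual dynamical systems. The purpose of this paper is to answer that question.

Let us fix the setting. We write $\p=\p_x$ and $D=\e\,\p$, and we multiply all Hamiltonian operators by the dispersion parameter $\e$. A bihamiltonian structure of hydrodynamic type is a pair of compatible Hamiltonian operators
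\begin{equation}\label{hydro}
K_\alpha^{ij}=g^{ij}_\alpha(u)\,D+\sum_k\Gamma^{ij}_{k,\alpha}(u)\,(Du^k),\qquad \alpha=1,2,
\end{equation}
with nondegenerate metrics $g_1, g_2$. We assume that it is holomorphic and semisimple near a point $u_0\in\C^n$, and we work in canonical coordinates. Thus
\[g_1^{ij}=f^i(u)\,\delta^{ij},\qquad g_2^{ij}=u^if^i(u)\,\delta^{ij},\]
and the numbers $u_0^1,\dots,u_0^n$ are distinct and nonzero. There is no summation over repeated indices. We put $K_\la=K_2-\la K_1$ and $g_\la=g_2-\la g_1$.

A deformation of \eqref{hydro} is a pair of compatible Hamiltonian operators
\[\tK_\alpha=K_\alpha+\sum_{d\ge2}\e^d\sum_{l=0}^dK_{\alpha,d,l}(u,u_x,\dots)\,\p^{d-l},\]
where the entries of $K_{\alpha,d,l}$ are differential polynomials of degree $l$. If we set all derivatives of $u$ equal to zero and replace $D$ by a variable $p$, we obtain matrices $\pi_\alpha(u,p)$ of power series in $p$, which we call the \emph{linear symbols}. The roots of the polynomial $\det(\pi_2-\la\pi_1)$ in $\la$ are invariant under Miura type transformations, and they have the form
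\begin{equation}\label{central}
\la^i(u,p)=u^i+3f^i(u)\,c_i(u^i)\,p^2+\mathcal{O}(p^4).
\end{equation}
The functions $c_i$ are the central invariants \cite{DLZ1, DLZ2}. Two deformations are related by a Miura type transformation if and only if their central invariants agree \cite{LZ1, DLZ1}. Each system $u_t=A(u)u_x$ that is Hamiltonian with respect to both $K_1$ and $K_2$ extends uniquely to a bihamiltonian system of the deformation \cite{DLZ3}. These extensions form the associated hierarchy.

The basic example is the structure of the dispersionless KdV hierarchy,
\begin{equation}\label{dkdv}
K_1=D,\qquad K_2=u\,D+\tfrac12(Du).
\end{equation}
A constant central invariant gives the KdV hierarchy, and a linear one gives the Camassa--Holm hierarchy. For general $c(u)$ the deformation was computed up to $\e^4$ by Lorenzoni \cite{Lor} and up to $\e^8$ by Arsie and Lorenzoni \cite{AL}. Liu and Zhang \cite{LZ} expressed the hope that these hierarchies would find applications in spite of being infinite series, and they asked for a full description of the case $c\sim 1/u$. Constructions to all orders are available for semisimple Frobenius manifolds with $c_i=\frac1{24}$ \cite{DZ, LWZ, BR} and for scalar hierarchies with a tau structure \cite{YZ}; see also \cite{BXY}. They are again formal. Factorial bounds are known for the related genus expansions of topological recursion \cite{BEG}. We know of no estimate for the general deformation, even for \eqref{dkdv}.

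Expand a series $F=\sum_d\e^dF_d(u,u_x,\dots)$ in powers of $u-u_0$. Its part of degree $m$ is a formal Fourier multiplier in $m$ wave numbers $k_1,\dots,k_m$. We say that $F$ has \emph{convergent symbols} if these multipliers converge for $|k_1|+\dots+|k_m|<\delta$, with $\delta$ independent of $m$, and grow at most geometrically in $m$ (Definition \ref{dfn-conv}). This implies the Gevrey estimate
\begin{equation}\label{gevrey}
|F_d(u(x),u_x(x),\dots)|\le C^{d+1}\,d!
\end{equation}
locally in $x$, for every holomorphic function $u(x)$ with values near $u_0$.

\begin{thm}\label{thm-1}
Let $c_i$ be arbitrary functions holomorphic near $u^i_0$. Then \eqref{hydro} has a deformation with central invariants $c_1,\dots,c_n$ which has convergent symbols. Every flow of its hierarchy with holomorphic leading term has convergent symbols, and so do suitable densities of its two Hamiltonians.
\end{thm}

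The deformation is given in closed form by \eqref{fixed} and \eqref{Ktilde}. For \eqref{dkdv}, all of it is encoded in the single equation
\begin{equation}\label{scalar}
U(\la)=u+\frac{\e^2}{2\pi \mathrm{i}}\oint\frac{c(\mu)}{\la-\mu}
\left(\frac{3\,U_{xx}(\mu)}{\mu-U(\mu)}+\frac{15\,U_x(\mu)^2}{4\,(\mu-U(\mu))^2}\right)d\mu ,
\end{equation}
where $\mu$ runs over a small circle around $u_0$ and $\la$ lies outside it.

The construction labels the flows by the elements $\psi$ of a Banach algebra $W$ of functions of $\la$. We write them as
\begin{equation}\label{formal-flow}
\e\,u_t=X_\psi=\sum_{d\ge1}\e^dX_{\psi,d}(u,u_x,\dots).
\end{equation}
The algebra $W$ depends on a small radius, which can be chosen so that any given finite set of holomorphic flows occurs in \eqref{formal-flow}. Our second theorem replaces these series by exact equations.

\begin{thm}\label{thm-2}
Assume that $c_i(u_0^i)\ne0$ for all $i$. There are a ball $\B$ in a Banach space $\Q$, a holomorphic map $u:\B\to\C^n$, and a system
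\begin{equation}\label{exact}
\e^2q_{xx}=F(q,\e q_x),\qquad q_{t}=\xi_\psi(q)\,q_x\quad(\psi\in W),
\end{equation}
where $F:\B\times\Q\to\Q$ and $\xi_\psi:\B\to\mathrm{End}(\Q)$ are holomorphic and independent of $\e$, with the following properties.
\begin{itemize}
\item[i)] The system is compatible: it defines pairwise commuting holomorphic vector fields on $\B\times\Q$.
\item[ii)] Let $q^\e(x,t)$ be solutions on a fixed domain, and let each of their $x$-derivatives be bounded uniformly as $\e\to0$. Then $u(q^\e)$ satisfies \eqref{formal-flow} to all orders in $\e$.
\item[iii)] Let $v(x)$ be a holomorphic germ with $v(0)=u_0$, and let $\sum_d\e^du^{[d]}(x,t)$ be the formal solution of \eqref{formal-flow} with Cauchy datum $v$. Then for small $\e>0$ there are solutions $q^\e$ of \eqref{exact}, holomorphic on a polydisc $|x|,|t|<\tau$ independent of $\e$, such that
\[\Big|u(q^\e)-\sum_{d<N}\e^du^{[d]}\Big|\le C^{N+1}N!\,\e^N\qquad\mbox{for all } N .\]
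\end{itemize}
\end{thm}

The system \eqref{exact} also has solutions that oscillate on the scale $\e$ with fixed amplitude. Such solutions cannot be seen in the formal theory.

\begin{thm}\label{thm-3}
Assume in addition that $u_0$, $f^i$ and $c_i$ are real. There is $\eta>0$ with the following property. For each $i$ choose an integer $N_i\ge0$ and $2N_i+1$ distinct real numbers in $(u^i_0-\eta,u^i_0+\eta)$. To this choice corresponds a real torus of dimension $N_1+\dots+N_n$, embedded in $\B\times\Q$, which is invariant under all real flows \eqref{exact} and on which these flows are linear. In particular, the resulting solutions $u(x,t)$ are real analytic and quasi-periodic on all of $\R^2$.
\end{thm}

The Dubrovin--Zhang hierarchy of a semisimple Frobenius manifold is bihamiltonian with $c_i=\frac1{24}$ \cite{LWZ}. So Theorems \ref{thm-1} and \ref{thm-2}, and in the real case Theorem \ref{thm-3}, apply to it after a Miura type transformation.

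One cannot expect the series themselves to converge. Suppose that the operators $\tK_\alpha$ satisfy an estimate like \eqref{gevrey} with $(d!)^\sigma$, $\sigma<1$, in place of $d!$. Taking $u$ constant and applying them to $1/(1-x)$, we see that their linear symbols are entire functions of $p$. The linear symbols of differential and differential-difference operators are entire as well.

\begin{thm}\label{thm-4}
\mbox{}
\begin{itemize}
\item[i)] The structure \eqref{dkdv} has a deformation with holomorphic central invariant $c$ and entire linear symbols if and only if $c$ is a polynomial of degree at most one.
\item[ii)] The bihamiltonian structure of the quantum cohomology of $\PP^2$ has no deformation with $c_i=\frac1{24}$ and entire linear symbols.
\end{itemize}
\end{thm}

Theorem \ref{thm-1} is proved without cohomology. We deform $K_\la$ separately over different parts of the $\la$-sphere. Near $\la=u^i$ it is the sum of a constant operator and a Virasoro operator without central term, and we add a central term proportional to $c_i(\la)$. Elsewhere we leave it unchanged. A Riemann--Hilbert problem glues the pieces together, and Liouville's theorem forces the result to be linear in $\la$. All of this takes place in a Banach algebra on which $D$ is a bounded operator of small norm, so that the contraction principle applies.

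Several ingredients come from earlier work. The symbolic representation is due to Gelfand and Dickey \cite{GD}. Viewing a pencil as a family over the $\la$-sphere goes back to Gelfand and Zakharevich \cite{GZ}, and the local use of a Virasoro field near each $\la=u^i$ is similar to that of Bakalov and Milanov \cite{BM}. For \eqref{dkdv}, the second equation of \eqref{exact} is the universal hierarchy of Mart\'{\i}nez Alonso and Shabat \cite{MS}. When $c$ is rational, the first one is a differential constraint of the kind that leads to energy dependent Schr\"odinger operators \cite{AF, MS}. The tori are constructed from an analogue of Dubrovin's equations \cite{Du1}.

Section \ref{sec-2} introduces the algebra of series with convergent symbols. Section \ref{sec-3} contains three lemmas on Hamiltonian structures. In Section \ref{sec-4} we construct the deformation and prove Theorem \ref{thm-1}, and in Section \ref{sec-5} we prove Theorems \ref{thm-2} and \ref{thm-3}. Section \ref{sec-6} treats examples and proves Theorem \ref{thm-4}. Section \ref{sec-7} lists some open questions.

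\section{Differential polynomials with convergent symbols}\label{sec-2}

Put $y^i=u^i-u^i_0$. We consider series $F=\sum_{d\ge0}\e^dF_d$, where $F_d$ is a differential polynomial of degree $d$ whose coefficients are power series in $y$. Such a series can be written uniquely as
\[F=\sum_{m\ge0}\ \sum_{I=(i_1,\dots,i_m)}F_I(\e\p_{x_1},\dots,\e\p_{x_m})\,y^{i_1}(x_1)\cdots y^{i_m}(x_m)\Big|_{x_1=\dots=x_m=x},\]
where the formal power series $F_I(k_1,\dots,k_m)$ are invariant under simultaneous permutations of the $i_j$ and the $k_j$. They are the \emph{symbols} of $F$. In the same way an operator $A=\sum_jA_jD^j$ has symbols $A_I(k_1,\dots,k_m;p)$, in which $p$ stands for $D$ acting on the argument of $A$.

For $\delta>0$ define
\[\Omega_m=\{k\in\C^m:\ |k_1+\dots+k_m|+|k_1|+\dots+|k_m|<2\delta\}.\]

\begin{dfn}\label{dfn-conv}
For $\rho,\delta>0$, let $\A=\A_{\rho,\delta}$ and $\OP=\OP_{\rho,\delta}$ be the spaces of series $F$ and of operators $A$ whose symbols are Taylor series of holomorphic functions on $\Omega_m$ and $\Omega_{m+1}$ respectively, with
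\[\|F\|=\sum_{m,I}\rho^m\sup_{\Omega_m}|F_I|<\infty,\qquad \|A\|=\sum_{m,I}\rho^m\sup_{\Omega_{m+1}}|A_I|<\infty .\]
A series or an operator has convergent symbols if it belongs to one of these spaces.
\end{dfn}

We denote the formal adjoint of $A$ by $A^\dagger$, and the Fr\'echet derivative of $F$ by $F_*$. The latter is the row of operators $\sum_s\frac{\p F}{\p u^{i,s}}\p^s$, where $u^{i,s}=\p^su^i$.

\begin{lem}\label{lem-alg}
The spaces $\A$ and $\OP$ are Banach algebras, and
\[\|AF\|\le\|A\|\,\|F\|,\qquad \|A^\dagger\|=\|A\|,\qquad \|D\|\le\delta .\]
Multiplication by $F$ is an operator of norm at most $\|F\|$. The entries of $F_*$ lie in $\OP_{\rho/2,\delta}$ and have norm at most $\|F\|/\rho$.
\end{lem}
\begin{prf}
Both spaces are weighted $\ell^1$-sums of spaces of bounded holomorphic functions, so they are complete. By the triangle inequality, the family of domains $\Omega_m$ is stable under deleting some of the $k_j$, and under replacing several of the $k_j$ by their sum. Write $\Sigma k$ for the sum of the entries of $k$. The symbols of $FG$, $AF$ and $A\circ B$ are obtained by averaging over permutations the products
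\[F_I(k)\,G_J(k'),\qquad A_I(k;\Sigma k')\,F_J(k'),\qquad A_I(k;\Sigma k'+p)\,B_J(k';p).\]
This gives all the estimates for products. The symbols of $A^\dagger$ are $A_I(k;-p-\Sigma k)$, and this substitution preserves $\Omega_{m+1}$. The symbol of $D$ is $p$, and $\Omega_1=\{|p|<\delta\}$. Finally, a symbol $F_I$ in $m$ variables contributes $mF_I$ to $F_*$, and $m(\rho/2)^{m-1}\le\rho^{m-1}$.
\end{prf}

\begin{lem}\label{lem-gev}
Let $F\in\A$. Then the coefficients of all $F_d$ converge for $|y^i|\le\rho/2$. If $u(x)$ is holomorphic on $|x-x_0|<\tau$ and $|y^i(x)|\le\rho/2$ there, then
\[|F_d(u,u_x,\dots)(x_0)|\le\|F\|\,d!\,\Big(\frac{2\mathrm{e}}{\delta\tau}\Big)^d .\]
For $A\in\OP$ and a holomorphic function $\theta$ on the same disc, the coefficient of $\e^d$ in $A\theta$ satisfies this bound with $\|A\|\sup|\theta|$ in place of $\|F\|$.
\end{lem}
\begin{prf}
The case $d=0$ is clear. Let $s_1+\dots+s_m=d\ge1$. For $\delta'<\delta$ the polydisc $|k_j|\le\delta' s_j/d$ lies in $\Omega_m$. By Cauchy's inequality the coefficient of $k_1^{s_1}\cdots k_m^{s_m}$ in $F_I$ is bounded by
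\[\sup|F_I|\,\frac{(d/\delta)^d}{\prod s_j^{s_j}}\le\sup|F_I|\,\Big(\frac{\mathrm{e}}{\delta}\Big)^d\frac{d!}{\prod s_j!}.\]
We also have $|\p^sy^i(x_0)|\le\frac\rho2\,s!\,\tau^{-s}$, and there are at most $2^{m+d-1}$ choices of $(s_1,\dots,s_m)$. Summing absolute values gives both the convergence and the bound. For operators there is one more variable, and the count is at most $2^{m+d}$.
\end{prf}

\section{Hamiltonian structures and their gauge transformations}\label{sec-3}

For operators $K$ and $B$ that vanish at $\e=0$ we put
\[K^B=K(1+BK)^{-1}.\]
The following rules are immediate:
\begin{gather}
(K^B)^{B'}=K^{B+B'},\qquad K^B(\theta+BK\theta)=K\theta,\label{rules}\\
(J^{-1}KJ^{-\dagger})^{J^\dagger BJ}=J^{-1}K^BJ^{-\dagger}.\label{cov}
\end{gather}
Here $J$ is invertible and $J^{-\dagger}=(J^\dagger)^{-1}$. The first lemma is the variational form of the gauge transformations of \v{S}evera and Weinstein \cite{SW}.

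\begin{lem}\label{lem-gauge}
Let $K$ be a Hamiltonian operator and $\beta$ a covector of differential polynomials, both vanishing at $\e=0$, and let $B=\beta_*-\beta_*^\dagger$. Then $K^B$ is Hamiltonian.
\end{lem}
\begin{prf}
Let $\mathcal{L}_X$ be the Lie derivative along the evolutionary vector field $X$. The equation $\frac{d}{ds}K(s)=\mathcal{L}_{K(s)\beta}K(s)$ with $K(0)=K$ has a unique solution, found order by order in $\e$. The Schouten bracket of $K(s)$ with itself satisfies a linear homogeneous equation and vanishes at $s=0$. Hence $K(s)$ is Hamiltonian. For every Hamiltonian operator the Jacobi identity gives $\mathcal{L}_{K\beta}K=-K(\beta_*-\beta_*^\dagger)K$, see \cite{Dor}. So $\frac{d}{ds}K(s)=-K(s)BK(s)$, and therefore $K(s)=K^{sB}$.
\end{prf}

The next lemma says that the Virasoro operator is a gauge transform of $D$. It is an operator version of the formula of Alekseev and Shatashvili \cite{AS} for the symplectic form of a coadjoint orbit.

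\begin{lem}\label{lem-vir}
Let $w$ be a nonvanishing scalar field, $a$ a constant, and $\vp=\log w+\mathrm{const}$. Put
\[L=w^2+a\Big(\tfrac14(D\vp)^2-\tfrac12D^2\vp\Big),\quad M=4LD+2(DL)-aD^3,\quad b=-\tfrac a4\,w^{-1}D\,w^{-1}.\]
Then the Fr\'echet derivative $L_w$ of $L$ with respect to $w$ satisfies
\begin{equation}\label{vir}
L_w\circ D\circ w=\tfrac12M,\qquad L_w^\dagger=2(1+bD)\circ w,\qquad L_w\,D^b\,L_w^\dagger=M .
\end{equation}
\end{lem}
\begin{prf}
If $w$ varies by $D(w\xi)$, then $\vp$ varies by $\xi D\vp+D\xi$, and $L$ varies by $\xi DL+2LD\xi-\frac a2D^3\xi$. This is the first identity. The second is the adjoint of
\[L_w=2w-\tfrac a2\,w\circ D\circ w^{-1}\circ D\circ w^{-1}.\]
The third follows from the first two, since $D^b=D(1+bD)^{-1}$.
\end{prf}

We now describe the pencil $K_\la$ near one of its eigenvalues.

\begin{lem}\label{lem-local}
For each $i$ there are functions $\ell_i(u,\la)$ and $z_i^j(u,\la)$, $j\ne i$, holomorphic near $(u_0,u_0^i)$, which form a coordinate system in $u$ and have the following properties. First,
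\begin{equation}\label{ell}
\ell_i=(u^i-\la)\Big(\frac4{f^i(u)}+\mathcal{O}(u^i-\la)\Big).
\end{equation}
Second, for $\la\neq u^i$ the functions $w_i=\sqrt{\ell_i}$ and $z_i^j$ are orthonormal flat coordinates of $g_\la$.
\end{lem}
\begin{prf}
Substitute $u^i=\la+s^2$. The covariant form of the flat metric $g_\la$ becomes
\[\frac{4\,ds^2}{f^i}+\sum_{j\ne i}\frac{(du^j)^2}{(u^j-\la)f^j}.\]
It is holomorphic and nondegenerate near the point $s=0$, $u^j=u^j_0$, and it depends holomorphically on $\la$ near $u^i_0$. Take orthonormal flat coordinates $w_i, z_i^j$ which vanish at that point and whose differentials there are proportional to $ds, du^j$. The isometry $s\mapsto-s$ acts linearly on flat coordinates, so $w_i$ is odd in $s$ and the $z^j_i$ are even. Hence $\ell_i=w_i^2$ and $z_i^j$ are holomorphic in $(u,\la)$. Along $s=0$ the unit covector $dw_i$ is proportional to $ds$, which gives \eqref{ell}. At $(u_0,u^i_0)$ the Jacobian matrix of $(\ell_i,z_i^j)$ is triangular with nonzero diagonal.
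\end{prf}

\section{Bihamiltonian structures and their Riemann--Hilbert problem}\label{sec-4}

\subsection{Some preparations}

Let $\Delta_i$ be the disc $|\la-u_0^i|\le r$, and let $C_i$ be its boundary. We choose $r$ so small that the discs are disjoint and do not contain $0$, that $c_i$ is holomorphic and Lemma \ref{lem-local} holds near $\{u_0\}\times\Delta_i$, and that $\la=u_0^i$ is the only zero of $\ell_i(u_0,\la)$ in $\Delta_i$. The \emph{exterior} is the complement of the open discs in the Riemann sphere.

Let $W$ be the Banach algebra of functions on $C=\bigcup C_i$ that have an absolutely convergent Laurent series on each circle. For $h\in W$ let $h_-$ be the sum of the negative parts of these $n$ series, and put $h_+=h-h_-$. This gives a topological direct sum
\[W=W_+\oplus W_- .\]
Elements of $W_+$ extend holomorphically to the discs. Elements of $W_-$ extend to the exterior and vanish at infinity. We also use the subalgebra $W_\infty=\C\oplus W_-$ and the Banach $W_+$-module
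\[\Q=W/W_+,\]
and we write $[h]\in\Q$ for the class of $h$. The same definitions apply to functions with values in $\A$ or $\OP$, and give Banach algebras $W(\A)$, $W_+(\OP)$, and so on.

We drop the index $i$ from functions on $C$ and on the discs. Thus $\ell$ and $z$ are equal to $\ell_i$ and $(z_i^j)_{j\ne i}$ on $\Delta_i$. We put
\[a=-48\,c_i(\la)\ \mbox{ on }\Delta_i,\qquad \ell_0=\ell(u_0,\la),\qquad \vp(u,\la)=\tfrac12\log\frac{\ell(u,\la)}{\ell_0}\ \mbox{ on } C .\]
For $\la\in C$ we have $w=\sqrt{\ell_0}\,e^{\vp}$, so $e^\vp$ and $z$ are flat coordinates of $g_\la$.

Let $G(u,\la)$ be holomorphic near $\{u_0\}\times C$. Its Taylor coefficients in $y$ lie in $W$ and grow at most geometrically. So $G(U)=G(U(\la),\la)$ is defined for $U$ in $W^n$ or $W(\A)^n$ near $u_0$, with bounds that do not depend on $\delta$. If $G$ is holomorphic over the discs or over the exterior, this substitution preserves $W_+$ or $W_\infty$ respectively. In what follows we first fix $r$, then take $\rho$ small, and finally take $\delta$ small.

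For $U$ near $u_0$ define
\begin{equation}\label{LZ}
L(U)=\ell(U)+a\Big(\tfrac14\big(D\vp(U)\big)^2-\tfrac12D^2\vp(U)\Big),\qquad Z(U)=\big(L(U),z(U)\big).
\end{equation}
Our Riemann--Hilbert problem is to find $U$ such that
\begin{equation}\label{RH}
U\in W_\infty^n,\qquad U(\infty)=u,\qquad Z(U)\in W_+^n .
\end{equation}
Let $\Psi=(\ell,z)$ be the coordinate map of Lemma \ref{lem-local}, and put $\mathcal{N}(U)=\Psi^{-1}(Z(U))-U$. Both $\Psi$ and $\Psi^{-1}$ are holomorphic over the discs. So \eqref{RH} is equivalent to
\begin{equation}\label{fixed}
U=u-\mathcal{N}(U)_- .
\end{equation}

\begin{lem}\label{lem-RH}
The equation \eqref{fixed} has a solution $\bU\in W_\infty(\A)^n$ with $\|\bU-u\|=\mathcal{O}(\delta^2)$. It is the only formal solution, it has the form $u+\mathcal{O}(\e^2)$, and it does not depend on $r$.
\end{lem}
\begin{prf}
We have $\|u^i-u^i_0\|=\rho$ and $\|D\|\le\delta$. Hence on the ball $\|U^i-u^i\|<2\rho$ of $W(\A)^n$ the map $\mathcal{N}$ is holomorphic and bounded by a constant times $\delta^2$. By Cauchy's inequality its Lipschitz constant on the ball of radius $\rho$ is $\mathcal{O}(\delta^2/\rho)$. For small $\delta$ the right hand side of \eqref{fixed} is therefore a contraction of the smaller ball.

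Since $\mathcal{N}$ raises the order in $\e$ by two, \eqref{fixed} determines the coefficients of $\bU$ recursively. By induction they are rational in $\la$ with poles only at the points $u^i$, and the projection in \eqref{fixed} is the sum of the principal parts at these points. This description does not involve $r$.
\end{prf}

\subsection{The deformed bihamiltonian structure}

In this subsection $L, Z, \vp, w$ are evaluated at $\bU$, and Fr\'echet derivatives are taken with respect to $u$. We replace $\rho$ by $\rho/2$, as Lemma \ref{lem-alg} requires. The operator $\bU_*=1+\mathcal{O}(\delta^2)$ is invertible over $W_\infty(\OP)$. We have $Z=\Psi(V)$ with $V=u+\mathcal{N}(\bU)_+$, so $Z_*=\Psi'(V)V_*$ is invertible over $W_+(\OP)$. With $M$ as in Lemma \ref{lem-vir}, define
\begin{align*}
K^\infty&=\bU_*^{-1}\,K_\la(\bU)\,\bU_*^{-\dagger}&&\mbox{in the exterior},\\
K^+&=Z_*^{-1}\diag(M,D,\dots,D)\,Z_*^{-\dagger}&&\mbox{in the discs},\\
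B&=-\tfrac a4\,\vp_*^\dagger\,D\,\vp_*&&\mbox{on } C .
\end{align*}
Their norms on $C$ are $\mathcal{O}(\delta)$. The operator $K^\infty$ has a simple pole at infinity and $B_-$ vanishes there, so $B_-K^\infty$ is a matrix over $W_\infty(\OP)$ of norm $\mathcal{O}(\delta^2)$. We can therefore define
\begin{equation}\label{Ktilde}
\tK_\la=\begin{cases}K^\infty(1+B_-K^\infty)^{-1}&\mbox{in the exterior},\\ K^+(1-B_+K^+)^{-1}&\mbox{in the discs}.\end{cases}
\end{equation}

\begin{thm}\label{thm-pencil}
The two expressions \eqref{Ktilde} agree on $C$, and $\tK_\la=\tK_2-\la\tK_1$, where $(\tK_1,\tK_2)$ is a deformation of \eqref{hydro} with entries in $\OP$. Its root $\la^i(u,p)$ is the solution of
\begin{equation}\label{dispersion}
\ell_i(u,\la)+12\,c_i(\la)\,p^2=0,
\end{equation}
and its central invariants are $c_1,\dots,c_n$.
\end{thm}
\begin{prf}
Fix $\la\in C$ and let $J=(w,z)_*$. In orthonormal flat coordinates $K_\la$ is $D$ times the unit matrix. Hence
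\[K^\infty=J^{-1}DJ^{-\dagger},\qquad B=J^\dagger\diag(b,0,\dots,0)\,J,\qquad Z_*=\diag(L_w,1,\dots,1)\,J .\]
By \eqref{cov} and \eqref{vir} we get $K^+=(K^\infty)^B$. Then \eqref{rules} gives $(K^+)^{-B_+}=(K^\infty)^{B_-}$, which is the first claim.

Thus $\tK_\la$ is continuous on $\C$ and holomorphic off $C$, so it is an entire function with values in a Banach space. It grows at most linearly, so it has the form $\tK_2-\la\tK_1$.

Let $\la$ be a finite point of the exterior. Then $K^\infty$ is obtained from $K_\la$ by a Miura type transformation, so it is Hamiltonian. Moreover
\[B_-=\beta_*-\beta_*^\dagger,\qquad \beta=-\tfrac18\big(a\,\vp_*^\dagger(D\vp)\big)_-,\]
because the part of $\beta_*$ that contains second derivatives of $\vp$ is self-adjoint. By Lemma \ref{lem-gauge}, $\tK_\la$ is Hamiltonian. This holds for infinitely many $\la$, so $\tK_1$ and $\tK_2$ are compatible Hamiltonian operators. Since $\bU=u+\mathcal{O}(\e^2)$, we have $\tK_\la=K_\la+\mathcal{O}(\e^3)$.

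Passing to linear symbols is multiplicative, and it turns $L$ into $\ell(u,\la)$. The second line of \eqref{Ktilde} shows that, for $\la\in\Delta_i$ and small $p$, the determinant $\det(\pi_2-\la\pi_1)$ equals $p^n(4\ell_i-ap^2)$ up to a nonvanishing factor. This proves \eqref{dispersion}. By \eqref{ell} its root is $u^i+3f^ic_i(u^i)p^2+\mathcal{O}(p^4)$, and comparison with \eqref{central} gives the central invariants.
\end{prf}

\subsection{The flows}

We first construct flows on a space of functions $U(\la)$. They involve neither $\e$ nor the central invariants.

\begin{lem}\label{lem-chart}
The map $U\mapsto([\vp(U)],[z(U)])$ is biholomorphic from a neighbourhood of $u_0$ in $W_\infty^n$ onto a neighbourhood of $0$ in $\Q^n$.
\end{lem}
\begin{prf}
At $u_0$, the map $Y\mapsto([d\vp(Y)],[dz(Y)])$ from $W^n$ to $\Q^n$ is onto. Its kernel is defined by $d\ell(Y)\in\ell_0W_+$ and $dz(Y)\in W_+^{n-1}$. The matrix $(d\ell,dz)$ is invertible over $W_+$, and $d\ell_i$ is proportional to $du^i$ at $\la=u^i_0$. So the kernel is
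\[\{Y\in W_+^n:\ Y^i(u^i_0)=0\ \mbox{ for } i=1,\dots,n\}.\]
This space is a complement of $W_\infty^n=\C^n\oplus W_-^n$. Hence the differential of our map at $u_0$ is an isomorphism, and the inverse function theorem applies.
\end{prf}

It follows that
\[\U=\{U\in W_\infty^n\ \mbox{near } u_0:\ z(U)\in W_+^{n-1}\}\]
is a Banach manifold, and that $q=[\vp(U)]$ identifies it with a ball $\B\subset\Q$. It contains the constant functions near $u_0$. It also follows that for $\psi\in W$ and $U\in\U$ there is a unique $Y=Y_\psi(U)\in W_\infty^n$ such that
\begin{equation}\label{Y}
dz(Y)\in W_+^{n-1},\qquad \xi_\psi:=d\vp(Y)+\psi\,e^{-\vp}\in W_+ .
\end{equation}
Here $Y(\la)$ is regarded as a tangent vector at the point $U(\la)$. Both $Y_\psi$ and $\xi_\psi$ are holomorphic in $U$ and linear in $\psi$.

Let $\nabla$ be the Levi-Civita connection of $g_\la$. It is holomorphic over the whole exterior, including $\la=\infty$. Consider the equation
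\begin{equation}\label{Uflow}
U_t=\nabla_xY_\psi(U).
\end{equation}

\begin{lem}\label{lem-flows}
The equations \eqref{Uflow} are tangent to $\U$ and commute with each other. With $\xi=\xi_\psi$ they give
\begin{equation}\label{conseq}
(e^\vp)_t=(\xi e^\vp)_x,\qquad z_t=\big(dz(Y)\big)_x,\qquad q_t=\xi\,q_x,\qquad \e L_t=\tfrac12M\xi .
\end{equation}
\end{lem}
\begin{prf}
The functions $e^\vp$ and $z$ are flat coordinates, and $d(e^\vp)(Y)=\xi e^\vp-\psi$. This gives the first two formulae. The second one shows that $\nabla_xY\in W^n_\infty$ is tangent to $\U$. The first one reads $\vp_t=\xi\vp_x+\xi_x$, and $\xi_x\in W_+$, which gives the third. The fourth follows from the first identity in \eqref{vir}.

For commutativity we use an argument familiar from Whitham theory \cite{FFM}. Let $t', Y', \xi'$ belong to a second flow, and put $S=\nabla_{t'}Y-\nabla_tY'\in W^n_\infty$. Then $dz(S)\in W_+^{n-1}$, and
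\[d\vp(S)=e^{-\vp}\big((\xi e^\vp)_{t'}-(\xi'e^\vp)_t\big)=\xi_{t'}-\xi'_t+\xi\xi'_x-\xi'\xi_x\in W_+ .\]
By Lemma \ref{lem-chart}, $S=0$. Hence $(e^\vp)_{tt'}=(e^\vp)_{t't}$, and so $q_{tt'}=q_{t't}$.
\end{prf}

Now take $U=\bU$. The linear problem \eqref{Y} over $W(\A)$ differs by $\mathcal{O}(\rho)$ from the one at $u_0$, whose inverse is composed of projections, multiplications and evaluations. So it is solved by a Neumann series, and $Y=Y_\psi(\bU)\in W_\infty(\A)^n$. The computations of Lemma \ref{lem-flows} remain valid. We define the flow \eqref{formal-flow} by
\[X_\psi=\e\,\nabla_xY_\psi(\bU)\big|_{\la=\infty}\in\A^n .\]

\begin{lem}\label{lem-ham}
If $u$ evolves by \eqref{formal-flow}, then $\bU$ evolves by \eqref{Uflow}. Moreover, for every finite $\la$ in the exterior,
\begin{equation}\label{ham}
X_\psi=-\tK_\la\,\frac{\delta}{\delta u}\int\big(\psi\,\ell_0\,e^{\vp(\bU)}\big)_-(\la)\,dx .
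\end{equation}
\end{lem}
\begin{prf}
Write $X=X_\psi$. Both $\bU_*X$ and $\e\nabla_xY$ are variations of $\bU$ that extend to the exterior, equal $X$ at infinity, and change $Z$ by a function that extends to the discs. For the first this follows from \eqref{RH}, and for the second from \eqref{conseq}. Let $S$ be the term of lowest order in $\e$ of their difference. Then $S\in W_-^n$ and $\Psi'(u)S\in W_+^n$, so $S=0$. Thus $\bU_*X=\e\nabla_xY$, which is the first claim.

Define the covectors
\[\theta^\infty=\bU_*^\dagger\big(g_\la^{-1}Y\big)\in W_-(\A)^n,\qquad \theta^+=Z_*^\dagger\big(\tfrac12\xi,\ dz(Y)\big)\in W_+(\A)^n .\]
Since $K_\la=\e\nabla_x\circ g_\la$, we have $K^\infty\theta^\infty=X$. So \eqref{rules} gives
\begin{equation}\label{ham-1}
\tK_\la(\theta^\infty+B_-X)=X
\end{equation}
in the exterior. On $C$ we have $\theta^\infty=w_*^\dagger\,dw(Y)+z_*^\dagger\,dz(Y)$. By \eqref{vir}, \eqref{conseq} and \eqref{Y},
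\[\tfrac12L_w^\dagger\xi=w\xi+b\,D(w\xi)=dw(Y)+\psi\sqrt{\ell_0}+b\,w_*X .\]
Therefore
\[\theta^+=\theta^\infty+BX+\psi\,\ell_0\,\frac{\delta}{\delta u}\int e^\vp dx .\]
We project this equality to $W_-$ and substitute the result in \eqref{ham-1}. This gives \eqref{ham}.
\end{prf}

\subsection{Proof of Theorem \ref{thm-1}}

The deformation is provided by Theorem \ref{thm-pencil}, and like $\bU$ it does not depend on $r$. Taking $\la=0$ and $\la\to\infty$ in \eqref{ham}, we see that $X_\psi$ is Hamiltonian with respect to $\tK_2$ and $\tK_1$, with densities in $\A$. It remains to show that every holomorphic bihamiltonian system $u_t=A(u)u_x$ is the leading term of some $X_\psi$, when $r$ is small enough.

Such a system preserves every $K_\la$. By Tsarev's criterion \cite{Ts}, the tensor $A$ is then self-adjoint for every $g_\la$, and it is $\nabla$-closed as a vector valued $1$-form. The first property implies that $A$ is diagonal. The second implies that for $\la$ in the exterior $A=\nabla Y^\infty$, where the vector field $Y^\infty$ is normalized by $Y^\infty(u_0)=0$ and is holomorphic in $\la$.

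For $\la\in\Delta_i$ we use the coordinates $(s,u^j)$ from the proof of Lemma \ref{lem-local}. Being diagonal, $A$ is holomorphic in these coordinates and invariant under $s\mapsto-s$. Hence $A=\nabla Y^+$, where $Y^+$ vanishes at the point $s=0$, $u^j=u^j_0$ and is therefore invariant. So $dw(Y^+)$ is odd and $dz(Y^+)$ is even. This means that $d\vp(Y^+)$ and $dz(Y^+)$ are holomorphic over the discs.

For $\la\in C$ the field $Y^+-Y^\infty$ is parallel, so its components in the coordinates $(e^\vp,z)$ depend only on $\la$. We may add to $Y^\infty$ the parallel field with any given value in $W_\infty^n$ at $u_0$. By Lemma \ref{lem-chart} we can do this so that $dz(Y^+-Y^\infty)\in W_+^{n-1}$. Put $\psi=d(e^\vp)(Y^+-Y^\infty)$. Then $Y^\infty(u)$ satisfies \eqref{Y} at the constant function $U=u$. Thus $Y^\infty(u)=Y_\psi(u)$, and the leading term of $X_\psi$ is $\e A(u)u_x$. The theorem is proved.

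\section{The exact hierarchy and its solutions}\label{sec-5}

In this section $c_i(u^i_0)\ne0$, and $r$ is so small that $a$ is invertible in $W_+$. The parameter $\e$ is a positive number.

\subsection{The exact system}

We now read \eqref{RH} as an equation for a function $x\mapsto U(x)\in\U$. The only remaining condition is $[L(U)]=0$. We regard $\ell$ and $\vp$ as holomorphic maps from $\B$ to $W$, and put
\[F(q,p)=\Big[\,\frac{2\ell(q)}a+\frac12\big(\vp'(q)\,p\big)^2\Big],\qquad q\in\B,\quad p\in\Q .\]
By \eqref{LZ},
\[\mathcal{E}:=\e^2q_{xx}-F(q,\e q_x)=-2\,[L/a].\]
So the Riemann--Hilbert problem is the ordinary differential equation $\mathcal{E}=0$. Together with the flows $q_t=\xi_\psi q_x$ of Lemma \ref{lem-flows}, it forms the system \eqref{exact}. The map $u:\B\to\C^n$ is $u(q)=U(\infty)$. We shrink $\B$ so that $U$, $\vp$ and the maps $Y_\psi$, $\xi_\psi$ are bounded on a larger ball, and so that Lemma \ref{lem-gev} applies to the values of $u$.

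\subsection{Proof of Theorem \ref{thm-2}}

i) The last formula in \eqref{conseq} reads $L_t=\xi L_x+2\xi_xL-\frac a2\e^2\xi_{xxx}$. Since $\xi\in W_+$, it gives
\begin{equation}\label{propagate}
\mathcal{E}_t=\xi\,\mathcal{E}_x+2\xi_x\,\mathcal{E}.
\end{equation}
Thus each flow is a symmetry of the equation $\mathcal{E}=0$. On the phase space $\B\times\Q$, with coordinates $q$ and $p=\e q_x$, the derivations $\e\p_x$ and $\e\p_t$ become the vector fields
\[\bX q=p,\quad \bX p=F(q,p),\qquad \bT_\psi q=\xi_\psi p,\quad \bT_\psi p=\bX(\xi_\psi p).\]
They commute by \eqref{propagate} and Lemma \ref{lem-flows}.

\medskip
\noindent ii) The function $U$ that corresponds to $q^\e$ satisfies \eqref{fixed} with $u=u(q^\e)$. The expression $\mathcal{N}(U)$ is $\e^2$ times a holomorphic function of $\e, U, U_x, U_{xx}$. By induction on $k$, it follows that $U$ differs from the truncation of $\bU$ at order $\e^k$ by $\mathcal{O}(\e^{k+1})$, and that the same is true of each of its $x$-derivatives. We substitute this in \eqref{Uflow} and set $\la=\infty$. The result is \eqref{formal-flow} up to order $\e^k$.

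\medskip
\noindent iii) Call a smooth function $h$ on $[0,\e_0]$, with values in a Banach space, a Gevrey function if $\|\p_\e^Nh\|\le C^{N+1}(N!)^2$ for all $N$. Its Taylor remainder of order $N$ at $\e=0$ is bounded by $C^{N+1}N!\,\e^N$. We use three standard facts, see \cite{Bal}:
\begin{itemize}
\item every series whose coefficients are bounded by $C^{d+1}d!$ is the Taylor series of a Gevrey function;
\item holomorphic maps take Gevrey functions to Gevrey functions, after $\e_0$ is decreased;
\item a Gevrey function with zero Taylor series is $\mathcal{O}(e^{-\kappa/\e})$ for some $\kappa>0$.
\end{itemize}

Substitute $v(x)$ in $[\vp(\bU)]$. We obtain a formal solution $\sum_d\e^dq_d(x)$ of $\mathcal{E}=0$ with $q_0(0)=0$. Since $\vp(\bU)\in W(\A)$, Lemma \ref{lem-gev} gives $\|q_d(x)\|\le C^{d+1}d!$ on a disc around $x=0$. Choose a Gevrey function $\hat q$ with this Taylor series, taking values in the bounded holomorphic $\Q$-valued functions on that disc. On a smaller disc the function $\e^2\hat q_{xx}-F(\hat q,\e\hat q_x)$ is Gevrey with zero Taylor series. So it is $\mathcal{O}(e^{-\kappa/\e})$.

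Let $\Lambda$ be a Lipschitz constant of $\bX$ on a ball around the origin of $\B\times\Q$. For small $x$ and $\e$ the point $(\hat q,\e\hat q_x)$ lies in the ball of half that radius. Let $q^\e(x)$ be the exact solution of $\mathcal{E}=0$ that has the same Cauchy data as $\hat q$ at $x=0$. Gronwall's inequality along rays gives
\[\|q^\e-\hat q\|+\|\e q^\e_x-\e\hat q_x\|\le C\,e^{(\Lambda|x|-\kappa)/\e}\]
as long as the solution stays in the ball. Hence for small $\e$ it exists on a fixed disc of radius at most $\kappa/2\Lambda$, and there it differs from $\hat q$ by $\mathcal{O}(e^{-\kappa/2\e})$.

The equation $q_t=\xi_\psi(q)q_x$ does not contain $\e$. By the Cauchy--Kovalevskaya theorem in scales of Banach spaces \cite{Ni}, it has a solution $\Phi(h)$ on a fixed polydisc for every holomorphic Cauchy datum $h$ uniformly close to $q_0$. The map $\Phi$ is bounded and holomorphic, being a uniform limit of Picard iterates. We put $q^\e(x,t)=\Phi(q^\e)$. By \eqref{propagate}, all $t$-derivatives of $\mathcal{E}$ vanish at $t=0$. So $q^\e(x,t)$ solves \eqref{exact}.

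This solution differs by $\mathcal{O}(e^{-\kappa/2\e})$ from the Gevrey function $\Phi(\hat q)$. The Taylor series of $\Phi(\hat q)$ is the unique formal solution of $q_t=\xi_\psi q_x$ with datum $\sum\e^dq_d$. By Lemma \ref{lem-ham}, that formal solution is $[\vp(\bU)]$ evaluated on $\sum\e^du^{[d]}$. We apply the map $u$ and use the inequality $e^{-\kappa/2\e}\le N!\,(2\e/\kappa)^N$. This gives the required estimate, and the theorem is proved.

\subsection{Proof of Theorem \ref{thm-3}}

We call $h\in W$ real if $h(\bar\la)=\overline{h(\la)}$, and we call a flow real if $\psi$ is real. The functions $\ell$ and $a$ are real, and each $z^j_i$ is real or purely imaginary. So a real $q$ corresponds to a real $U$, and then $\xi_\psi$ is real for real $\psi$.

\medskip
\noindent Step 1: The torus.

We describe the data on the disc $\Delta_i$ and omit the index $i$. Let $\sigma$ be the sign of $f^i(u_0)c_i(u^i_0)$. Number the chosen points so that $\sigma e_0<\dots<\sigma e_{2N}$, and put $R(\la)=\prod_k(\la-e_k)$. For $j=1,\dots,N$, the real curve $\nu^2=\sigma R(\gamma)$ has an oval over the interval with ends $e_{2j-2}$ and $e_{2j-1}$. Let $(\gamma_j,\nu_j)$ be a point of this oval. The form $d\vartheta_j=d\gamma_j/\nu_j$ is analytic and has no zeros on it. Let $\mathbb{T}$ be the product of the ovals of all the discs.

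Put $\Pi(\la)=\prod_j(\la-\gamma_j)$, and define $q:\mathbb{T}\to\Q$ by
\begin{equation}\label{ansatz}
q=\Big[\,\frac12\log\frac{R(\la)}{(\la-u^i_0)\,\Pi(\la)^2}\Big]\quad\mbox{on } C_i .
\end{equation}
If $\alpha,\beta$ lie within $\eta$ of $u^i_0$, then $\log\frac{\la-\alpha}{\la-\beta}=\int_\alpha^\beta\frac{ds}{\la-s}$ has norm at most $|\alpha-\beta|/(r-\eta)$ on $C_i$. We apply this to the pairs $(e_{2N},u^i_0)$, $(e_{2j-2},\gamma_j)$ and $(e_{2j-1},\gamma_j)$. The intervals under the ovals are disjoint, so the logarithm in \eqref{ansatz} has norm at most $3\eta/(r-\eta)$. Thus $q(\mathbb{T})\subset\B$ for small $\eta$, whatever the numbers $N_i$ are.

By \eqref{ansatz} and \eqref{ell}, the function $\ell(q)\,\Pi^2/R$ is a real invertible element of $W_+$. On the real diameter of $\Delta_i$ it has the sign of $-f^i$, which is also the sign of $\sigma a$. So we can write
\[\ell=\frac{\sigma aR}{4G^2},\]
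where $G$ is $\Pi$ times an invertible element of $W_+$ that is positive on the real diameter. The product $Ge^\vp$ does not depend on the point of $\mathbb{T}$. Let $r_j=1/G_\la(\gamma_j)$ be the residue of $1/G$ at $\gamma_j$. It is a real analytic function on $\mathbb{T}$ without zeros. For real $\psi$ define
\[\hat\bX=\sum r_j\frac{\p}{\p\vartheta_j},\qquad \hat\bT_\psi=\sum\xi_\psi(\gamma_j)\,r_j\frac{\p}{\p\vartheta_j},\]
where the sums run over all the ovals. On $C_i$ we have
\[dq=\Big[\sum_j\frac{d\gamma_j}{\la-\gamma_j}\Big],\qquad p:=\hat\bX q=\Big[\sum_j\frac{r_j\nu_j}{\la-\gamma_j}\Big].\]
So $q$ determines the $\gamma_j$ and the $r_j$, and then $p$ determines the $\nu_j$. The same holds for their differentials. Hence $(q,p)$ is an embedding of $\mathbb{T}$ in $\B\times\Q$.

\medskip
\noindent Step 2: The embedding takes $\hat\bX$ to $\bX$.

Consider a trajectory of $\e\p_x=\hat\bX$. Since $\vp_x=-G_x/G$, formula \eqref{LZ} becomes
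\[L=\frac{a\,H}{4G^2},\qquad H=\sigma R+\e^2(2GG_{xx}-G_x^2)\in W_+ .\]
At $\la=\gamma_j$ we have $G=0$ and $\e G_x=-\e\gamma_{j,x}G_\la=-\nu_j$. Hence $H(\gamma_j(x),x)=0$. Differentiate this identity in $x$. Since $H_x=2\e^2GG_{xxx}$ vanishes at $\gamma_j$, we get $H_\la(\gamma_j)\,\gamma_{j,x}=0$. The zeros of $\e\gamma_{j,x}=r_j\nu_j$ are isolated, so $H_\la(\gamma_j)=0$ for all $x$. Thus $H$ is divisible by $\Pi^2$ in $W_+$. This means that $L\in W_+$, that is, $\mathcal{E}=0$.

\medskip
\noindent Step 3: The embedding takes $\hat\bT_\psi$ to $\bT_\psi$.

The formula for $dq$ gives $\hat\bT_\psi q=\xi_\psi p$. By Lemma \ref{lem-flows} this implies $\hat\bT_\psi e^\vp=\hat\bX(\xi_\psi e^\vp)$, and therefore
\[\hat\bT_\psi(1/G)=\hat\bX(\xi_\psi/G).\]
Both sides are meromorphic in the discs. Integrating around $\gamma_j$ we get $\hat\bT_\psi r_j=\hat\bX(\xi_\psi(\gamma_j)r_j)$, which says that $[\hat\bT_\psi,\hat\bX]=0$. Hence $\hat\bT_\psi p=\hat\bX(\xi_\psi p)$, as required.

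\medskip
\noindent Step 4: The flows are linear.

By Steps 2 and 3 and Theorem \ref{thm-2}, the fields $\hat\bX$ and $\hat\bT_\psi$ span a commutative Lie algebra $\mathfrak{t}$. Fix a point of $\mathbb{T}$ and a real $\xi\in W_+$, and take $\psi=\xi e^\vp$ with $\vp$ evaluated at this point. Then \eqref{Y} gives $Y_\psi=0$ and $\xi_\psi=\xi$ there. The values $\xi(\gamma_j)$ are arbitrary, so $\mathfrak{t}$ spans every tangent space. Its flows therefore act transitively on the compact connected manifold $\mathbb{T}$. They preserve each element of $\mathfrak{t}$, so an element that vanishes at one point is zero. It follows that $\mathbb{T}$ is the quotient of $\mathfrak{t}$ by a lattice and that the flows are translations. The theorem is proved.

\section{Some examples}\label{sec-6}

\subsection{The dispersionless KdV structure}

For \eqref{dkdv} we have $\ell=4(u-\la)$, and there are no functions $z$. Writing $L=4(V-\la)$, we find
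\begin{equation}\label{V}
V=U-\e^2c(\la)\left(\frac{3U_{xx}}{\la-U}+\frac{15\,U_x^2}{4(\la-U)^2}\right).
\end{equation}
So \eqref{fixed} is the equation \eqref{scalar}. The relation \eqref{dispersion} becomes
\begin{equation}\label{disp-scalar}
\la=u+3\,c(\la)\,p^2,\qquad\mbox{that is,}\qquad \la=u+\sum_{g\ge1}\frac{(3p^2)^g}{g!}\,\p_u^{g-1}\big(c(u)^g\big).
\end{equation}
The coefficient $9cc'$ of $p^4$ agrees with the coefficient $A_{2,0}$ in \cite{Lor, LZ}.

The conditions \eqref{Y} give $\xi_\psi=(\psi e^{-\vp})_+$. For $\psi=\la+u_0/2$ this is $\xi=\la+u/2$, and the corresponding flow is
\begin{equation}\label{gen-kdv}
u_t=\frac32uu_x+\p_x\,\frac1{2\pi \mathrm{i}}\oint U\,d\la=\frac32uu_x+\e^2\Big(3c\,u_{xx}+\frac{15}4c'u_x^2\Big)_x+\mathcal{O}(\e^4).
\end{equation}

\begin{emp}
On the tori of Theorem \ref{thm-3} we have $U=\la-R/\Pi^2$, so that
\[u=\sum_ke_k-2\sum_j\gamma_j,\qquad \e^2\gamma_{j,x}^2=\frac{R(\gamma_j)}{3c(\gamma_j)\,\Pi'(\gamma_j)^2},\qquad \gamma_{j,t}=\Big(\gamma_j+\frac u2\Big)\gamma_{j,x}.\]
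By Lagrange interpolation these equations integrate to
\[\e\sum_{j=1}^N\int^{\gamma_j}\la^m\sqrt{\frac{3c(\la)}{R(\la)}}\,d\la=\delta_{m,N-1}\Big(x+\frac t2\sum_ke_k\Big)+\delta_{m,N-2}\,t+\mathrm{const}\]
for $0\le m<N$. For constant $c$ this is the Jacobi inversion problem of the KdV equation. For $N=1$, the limit $e_2\to e_1$ is the solitary wave
\[u=e_0+2(e_1-\gamma),\qquad 3c(\gamma)\,\e^2\gamma_x^2=(\gamma-e_0)(\gamma-e_1)^2 .\]
\end{emp}

\begin{emp}
Let $c=\kappa/u$. The value $\kappa=-\frac1{24}$ is the case singled out in \cite{LZ}. The function \eqref{V} is holomorphic in the disc. In the exterior it has at most a simple pole at $\la=0$, and $V(\infty)=u$. Hence $V=u+v/\la$ with $v$ independent of $\la$. For the flow \eqref{gen-kdv}, the last formula in \eqref{conseq} becomes
\[u_t=\tfrac32uu_x+v_x,\qquad v_t=\tfrac12uv_x+u_xv+3\kappa\,\e^2u_{xxx}.\]
This is the Jaulent--Miodek system \cite{JM}. The scalar equation is its restriction to the formal invariant manifold
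\[v=3\kappa\,\e^2\Big(\frac{u_{xx}}u-\frac{5u_x^2}{4u^2}\Big)+\mathcal{O}(\e^4),\]
whose terms are all given by \eqref{scalar}.
\end{emp}

\subsection{Proof of Theorem \ref{thm-4}}

The roots $\la^i(u,p)$ are invariants of the equivalence class. So \eqref{dispersion} holds for every deformation with central invariants $c_i$.

\medskip
\noindent i) For $c=\alpha+\beta u$ we can take
\[\tK_1=D-3\beta D^3,\qquad \tK_2=uD+\tfrac12(Du)+3\alpha D^3 .\]
Conversely, suppose that the linear symbols are entire for all $u$ near $u_0$, and that $c\not\equiv0$. Choose $u_1$ near $u_0$ with $c(u_1)\ne0$. For $u$ and $\la$ near $u_1$ put
\[s_u(\la)=\frac{\la-u}{c(\la)} .\]
By \eqref{disp-scalar}, the inverse of $s_u$ is $\pi_2/\pi_1$ regarded as a function of $s=3p^2$. So this inverse extends to a meromorphic function $\Lambda_u$ on $\C$. Put
\[h(s)=\frac{s}{\Lambda_{u_1}(s)-u_1},\qquad \chi_u(s)=s+(u_1-u)\,h(s).\]
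These functions are meromorphic on $\C$, and they satisfy $h(s_{u_1}(\la))=1/c(\la)$ and $\chi_u(s_{u_1}(\la))=s_u(\la)$. Exchanging the roles of $u$ and $u_1$ gives a meromorphic function that is locally inverse to $\chi_u$. By the identity theorem $\chi_u$ is injective away from its poles, so it is a M\"obius transformation.

Suppose that $h$ has a pole in $\C$. Then $\chi_u$ is bounded at infinity for all $u\ne u_1$. This is impossible, since $s$ is a linear combination of two such functions. Hence $\chi_u$ is affine, and $h=\alpha+\beta s$ with $\alpha=1/c(u_1)\ne0$. Substituting $s=s_{u_1}(\la)$, we get $\alpha\,c(\la)=1-\beta(\la-u_1)$. So $c$ has degree at most one.

\medskip
\noindent ii) Fix a semisimple point $u$. We use the following facts from Lectures 4 and 5 of \cite{Du2}. As functions of $\la$, the odd flat coordinates $w_1,w_2,w_3$ continue analytically along all paths in $\C\setminus\{u^1,u^2,u^3\}$. Their monodromy group $\Gamma$ is generated by the reflections in three vectors which correspond to the $w_i$. The Gram matrix of these vectors is the symmetrized Stokes matrix, which up to the action of braids and signs is
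\[\begin{pmatrix}2&3&3\\3&2&3\\3&3&2\end{pmatrix}.\]

This matrix is nondegenerate and indecomposable, so the representation is irreducible. Therefore distinct vectors give distinct functions of $\la$. The form has signature $(1,2)$, and $\Gamma$ preserves a lattice. The vector of $w_1$ has positive square, so its stabilizer in $\Gamma$ is finite. On the hyperbolic plane the three generators act as half-turns about three non-collinear points. So $\Gamma$ is a non-elementary discrete group, and in particular it is not amenable.

Suppose that the linear symbols at $u$ are entire. Then $\det(\pi_2-\la\pi_1)=0$ defines an analytic curve in $\C\times\PP^1$. By \eqref{dispersion} it contains the graph of $p=\sqrt{-2}\,w_1(\la)$. Let $S$ be the normalization of the irreducible component that contains this graph. The function $p:S\to\C$ is proper, so the Riemann surface $S$ is parabolic.

Remove from $S$ the discrete set where $\la$ is ramified or takes one of the values $u^1,u^2,u^3,\infty$. The rest of $S$ is connected, so each of its points is an analytic continuation of $w_1$. Thus $S$ and the Riemann surface of $w_1$ agree up to discrete sets, and the latter is parabolic too. The Galois covering of $\C\setminus\{u^1,u^2,u^3\}$ with group $\Gamma$ is a finite covering of that surface. So it is also parabolic, and it carries no nonconstant bounded harmonic function. On the other hand, by a theorem of Lyons and Sullivan \cite{LS}, every Galois covering of a Riemannian manifold with non-amenable group carries such a function. This contradiction proves the theorem.

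\section{Conclusion}\label{sec-7}

We have shown that the formal hierarchies attached to holomorphic semisimple bihamiltonian structures have convergent symbols, and that for nonzero central invariants they are expansions of exact integrable systems. The results are local near a semisimple point, and they concern the representative constructed in Section \ref{sec-4}.

Three questions remain open. We have not proved that two equivalent deformations with convergent symbols are related by a Miura type transformation with convergent symbols. In particular, we make no claim about the growth of a Dubrovin--Zhang hierarchy in its normal coordinates. Next, the system \eqref{exact} has the exact conservation laws \eqref{conseq}, but we have not constructed Poisson brackets on its spaces of periodic solutions. Finally, the proof of Theorem \ref{thm-4} suggests that entire linear symbols require a very small monodromy group, and it would be interesting to classify the structures that have them.

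\end{document}
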